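\documentclass{article}
\usepackage[a4paper,margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setting}[theorem]{Setting}
\newenvironment{claimproof}{\begin{proof}\renewcommand{\qedsymbol}{$\diamond$}}{\end{proof}}
\newcommand{\eps}{\varepsilon}
\newcommand{\exth}{\delta_{\rm e}(\Delta)}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\hG}{\widehat G}
\renewcommand{\phi}{\varphi}

\title{The Optimal Range of Local Resilience for\\ Bounded Degree Spanning Subgraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
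\maketitle

\begin{abstract}
Let $\Delta\ge4$, $\gamma>0$ and $p\ge n^{-2/(\Delta+3)}$. We show that $G(n,p)$ asymptotically almost surely has the following property. However edges are deleted, as long as all degrees stay at least $(\Delta/(\Delta+1)+\gamma)pn$, what remains contains all $n$-vertex graphs of maximum degree at most $\Delta$ in which at least $C(\Delta,\gamma)p^{-2}$ vertices lie outside triangles. The constant $\Delta/(\Delta+1)$ and the order of magnitude of $p$ are both best possible. Allen, B\"ottcher, Kohayakawa and Neve had obtained this conclusion with the constant $1-1/(2\Delta)$ for $p\ge C(\log n/n)^{1/\Delta}$.

For $p\ge n^{-2/(\Delta+2)+\eps}$ we also determine, up to a constant factor, how many vertices must be left unused if all graphs of maximum degree at most $\Delta$ are to be embedded. The proofs apply hypergraph containers at several scales, in place of the sparse blow-up lemma.
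\end{abstract}

\section{Introduction}

Many theorems of extremal graph theory survive when the complete graph is replaced by a sparse random graph, and for each of them one would like to know how sparse that graph may be. We work with the binomial random graph $G(n,p)$, in which the pairs of $[n]$ are edges independently with probability $p$. An event whose probability is $1-o(1)$ as $n\to\infty$ is said to hold \emph{asymptotically almost surely} (a.a.s.). For Tur\'an-type theorems the correct range of $p$ was found by Conlon and Gowers~\cite{CG} and by Schacht~\cite{Sch}, and their results were later recovered by the container method~\cite{BMS,ST}.

For Dirac-type theorems the corresponding notion is \emph{local resilience}, due to Sudakov and Vu~\cite{SV}. An adversary removes a given proportion of the edges at each vertex, and one asks which large subgraphs must remain. This has been studied for Hamilton cycles~\cite{LS}, for tilings~\cite{BLS,NS} and for graphs of sublinear bandwidth~\cite{ABET,HLS}, among others. Triangles need special care. Huang, Lee and Sudakov~\cite{HLS} noticed that the adversary can cheaply destroy all triangles at $\Omega(p^{-2})$ vertices (see also~\cite{BLS}), so a spanning graph can be guaranteed only if that many of its vertices lie outside triangles.

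Our subject is the class of all graphs of maximum degree at most $\Delta$. Sauer and Spencer~\cite{SS} showed that minimum degree $(1-1/(2\Delta))n$ forces each $n$-vertex member of this class. Bollob\'as and Eldridge~\cite{BE} and Catlin~\cite{Cat} conjectured that the right constant is $\Delta/(\Delta+1)$, and Lin and Yang~\cite{LY} have just proved this for fixed $\Delta$ and large $n$. Allen, B\"ottcher, Kohayakawa and Neve~\cite{ABKN} gave a random analogue of the Sauer--Spencer theorem in terms of the following parameter.

\begin{definition}[Extension threshold]
Let $\exth$ be the infimum of the numbers $\delta$ with this property. For each $\gamma>0$ there is $\eta>0$ such that, whenever $n$ is large and $G,H$ are $n$-vertex graphs with $\delta(G)\ge(\delta+\gamma)n$ and $\Delta(H)\le\Delta$, each embedding into $G$ of an induced subgraph of $H$ on at most $\eta n$ vertices extends to an embedding of $H$.
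\end{definition}

\begin{theorem}[{\cite[Theorem 1.4]{ABKN}}]\label{thm:old}
Given $\Delta\ge2$ and $\gamma>0$, let $C$ be large and $p\ge C(\log n/n)^{1/\Delta}$. Then a.a.s.\ each spanning subgraph $G$ of $G(n,p)$ with $\delta(G)\ge(\exth+\gamma)pn$ contains all $n$-vertex graphs $H$ with $\Delta(H)\le\Delta$ in which at least $Cp^{-2}$ vertices lie in no triangle.
\end{theorem}

The same authors proved that $\Delta/(\Delta+1)\le\exth\le1-1/(2\Delta)$ and conjectured that the lower bound is the truth~\cite{ABKNrob,ABKN}. Their condition on $p$ comes from the sparse blow-up lemma~\cite{ABHKP}, which needs any $\Delta$ vertices to have common neighbours. They asked whether, for $\Delta\ge3$, it can be relaxed to the bound $p\ge(n^{-1}\log^3n)^{1/(\Delta-1/2)}$ in the universality theorem of Ferber and Nenadov~\cite{FN}.

Since then, a container theorem of Campos and Cheng~\cite{CC} has led to progress on two neighbouring problems. Campos, Morris, Morris and Riordan~\cite{CMMR} showed that for $p\ge n^{-2/(\Delta+2)+\eps}$ the random graph itself, with no edges deleted, contains all spanning graphs of maximum degree at most $\Delta$. Campos, Dahia, Marciano and Mota~\cite{CDMM} obtained a Ramsey theorem with the same exponent for graphs on a small linear number of vertices. As far as we know, the range of $p$ in Theorem~\ref{thm:old} has remained the best available for local resilience.

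\subsection{Our Results}

For every $\Delta\ge4$ we obtain the optimal form of Theorem~\ref{thm:old}.

\begin{theorem}\label{thm:main}
For all $\Delta\ge4$ and $\gamma,c>0$ there is $C>0$ such that, if
\[p\ge c\,n^{-2/(\Delta+3)},\]
then a.a.s.\ each spanning subgraph $G$ of $G(n,p)$ with $\delta(G)\ge\bigl(\frac{\Delta}{\Delta+1}+\gamma\bigr)pn$ contains all $n$-vertex graphs $H$ with $\Delta(H)\le\Delta$ in which at least $Cp^{-2}$ vertices lie in no triangle.
\end{theorem}

The constant $\Delta/(\Delta+1)$ cannot be lowered: if the adversary keeps only the edges across a slightly unbalanced partition into $\Delta+1$ parts, then every $K_{\Delta+1}$-tiling misses linearly many vertices. To discuss the range of $p$, put
\[\ell(n,p)=\max\Bigl\{p^{-2},\ n^{2-\Delta}p^{1-\binom{\Delta+1}2}\Bigr\}.\]
For $\Delta\ge3$, the second term is the larger one exactly when $p<n^{-2/(\Delta+3)}$. The next statement is the clique case of a construction of Nenadov and \v Skori\'c~\cite{NS}. We include a short proof for the range that we need.

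\begin{proposition}\label{prop:lower}
For all $\Delta\ge3$ and $\gamma>0$ there is $c>0$ such that, if $n^{-1/2}\le p\le n^{-2/(\Delta+3)}$, then a.a.s.\ $G(n,p)$ has a spanning subgraph of minimum degree at least $(1-\gamma)pn$ in which at least $\lfloor c\min\{n,\ell(n,p)\}\rfloor$ vertices lie in no copy of $K_{\Delta+1}$.
\end{proposition}

Let $H$ consist of disjoint copies of $K_{\Delta+1}$ and about $Cp^{-2}$ isolated vertices. Proposition~\ref{prop:lower} shows that the conclusion of Theorem~\ref{thm:main} fails, whatever $C$ is, when $\gamma$ is small, $p=o(n^{-2/(\Delta+3)})$ and $p^{-2}=o(n)$. In particular, the question from~\cite{ABKN} has a positive answer for all $\Delta\ge4$ and a negative answer for $\Delta=3$.

Below this density we can still embed all bounded degree graphs that leave the necessary number of vertices unused.

\begin{theorem}\label{thm:almost}
For all $\Delta\ge3$ and $\gamma,\eps>0$ there is $C>0$ such that, if $p\ge n^{-2/(\Delta+2)+\eps}$, then a.a.s.\ each spanning subgraph $G$ of $G(n,p)$ with $\delta(G)\ge\bigl(\frac{\Delta}{\Delta+1}+\gamma\bigr)pn$ contains all graphs $H$ with $\Delta(H)\le\Delta$ on at most $n-C\ell(n,p)$ vertices.
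\end{theorem}

By Proposition~\ref{prop:lower} and the construction from~\cite{HLS}, the order of the term $C\ell(n,p)$ is optimal. So is the exponent $2/(\Delta+2)$, at which $\ell(n,p)$ reaches $n$. Even for $K_{\Delta+1}$-tilings, in this range of $p$ the theorem improves the bound $O(p^{-(\Delta+2)/2})$ of~\cite{NS} on the number of uncovered vertices.

A special case of one of our lemmas confirms the conjectured value of the extension threshold. With Theorem~\ref{thm:old}, this gives the optimal degree constant for $\Delta=2,3$ as well.

\begin{theorem}\label{thm:ext}
For every $\Delta\ge1$ we have $\exth=\Delta/(\Delta+1)$.
\end{theorem}

The decisive idea behind Theorem~\ref{thm:ext} is the fixed point argument of Lin and Yang~\cite{LY}, which we adapt. Our use of the Campos--Cheng theorem follows the scheme of~\cite{CMMR}. The main new ingredients are two lemmas that cover exceptional vertices in the presence of an adversary, at densities where $\Delta$ vertices typically have no common neighbour, and an embedding lemma that avoids forbidden configurations in dense graphs of relative minimum degree just above $\Delta/(\Delta+1)$.

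\medskip\noindent\textbf{Organisation.} Section~\ref{sec:tools} fixes notation and proves two facts about $G(n,p)$, and Section~\ref{sec:cont} presents the container theorems. Section~\ref{sec:sketch} explains the strategy and states the key lemmas, from which Theorems~\ref{thm:main} and~\ref{thm:almost} are derived in Section~\ref{sec:proof}. The key lemmas are established in Sections~\ref{sec:cover} and~\ref{sec:dense}, and Proposition~\ref{prop:lower} in Section~\ref{sec:lower}.

\section{Notation and Main Tools}\label{sec:tools}

Throughout, $\Gamma\sim G(n,p)$ and $n$ is large. We write $|F|$ for the order of a graph $F$. When the graph is understood, $e(D)$ counts the edges inside a vertex set $D$, and $e(D,D')$ those between two disjoint sets. The neighbours of $v$ in $W$ form the set $N_G(v;W)$, of size $\deg_G(v;W)$. The common neighbours of a set $S$ in $W$ form $N^*_G(S;W)$, which is $W$ if $S=\emptyset$. The set $S$ together with all neighbours of its vertices is $N_G[S]$. An \emph{embedding} is an injective homomorphism. We identify a graph on $[n]$ with its edge set, and a map $\phi$ with the set of pairs $(x,\phi(x))$. For constants, $a\ll b$ means that $a$ is small enough in terms of $b$.

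Set $\lambda=(\Delta+2)/2$, and let $F$ be a graph with $\Delta(F)\le\Delta$. Using $e(F)\le\binom{|F|}2$ for $|F|\le\Delta+1$ and $e(F)\le\Delta|F|/2$ otherwise, we get
\begin{equation}\label{eq:m2}
e(F)-1\le\lambda(|F|-2)\qquad\text{if }|F|\ge2.
\end{equation}
Suppose that $\Delta\ge3$ and $p\ge n^{-1/\lambda}$. The sequence $n^jp^{\binom j2}$ is log-concave and $(np^{\Delta/2})^j$ is increasing, so the same two bounds give
\begin{equation}\label{eq:three}
n^{|F|}p^{e(F)}\ge\min\bigl\{n^3p^3,\ n^{\Delta+1}p^{\binom{\Delta+1}2}\bigr\}=\frac{n^3p}{\ell(n,p)}\qquad\text{if }|F|\ge3.
\end{equation}
We also record the identities
\begin{equation}\label{eq:ell}
n^{2-\Delta}p^{1-\binom{\Delta+1}2}=p^{-2}\bigl(np^{(\Delta+3)/2}\bigr)^{2-\Delta}=n\bigl(np^{\lambda}\bigr)^{1-\Delta}.
\end{equation}

Regularity is needed only for dense graphs. A pair $(A,B)$ is \emph{$\eps$-regular} if the density between any $A'\subseteq A$ and $B'\subseteq B$ with $|A'|\ge\eps|A|$ and $|B'|\ge\eps|B|$ is within $\eps$ of that of $(A,B)$. We use this standard consequence of the degree form of Szemer\'edi's lemma (see~\cite{KS}).

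\begin{lemma}[Regularity lemma]\label{lem:reg}
For all $\eps,d>0$ there is $r_1$ such that every large $n$-vertex graph $G$ has disjoint vertex sets $V_1,\dots,V_r$ of a common size $m\ge(1-\eps)n/r$, where $r\le r_1$, with the following property. The graph $R$ on $[r]$ in which $ij$ is an edge when $(V_i,V_j)$ is $\eps$-regular of density at least $d$ satisfies $\delta(R)\ge(\delta(G)/n-d-2\eps)r$.
\end{lemma}

\subsection{Probabilistic Tools}

We use Chernoff's bounds, including the hypergeometric case, and the bounded differences inequality without further reference (see~\cite{JLR}). The first lemma is a routine moment estimate.

\begin{lemma}[Extension counts]\label{lem:extcount}
Fix $k$, and for each $n$ fix a family $\mathcal W$ of at most $k$ subsets of $[n]$. A.a.s.\ the following holds for every graph $F$ with $|F|\le k$, every $D\subseteq V(F)$, every injection $\psi\colon D\to[n]$ and every choice of sets $W_a\in\mathcal W$ for $a\notin D$. For $D\subseteq D'\subseteq V(F)$ put $\mu(D')=p^{e(F)-e(D')}\prod_{a\notin D'}|W_a|$. Then at most
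\[2\mu(D)+(\log n)^{3k}\max_{D'\supsetneq D}\mu(D')\]
injections on $V(F)$ extend $\psi$, send each $a\notin D$ into $W_a$, and send each edge not inside $D$ to an edge of $\Gamma$.
\end{lemma}

\begin{proof}
Let $Z$ count these extensions and let $m=\lceil\log^2n\rceil$. Expand $\EE Z^m$ as a sum over sequences of $m$ potential extensions. Given the earlier terms of a sequence, classify the next by the set $D'$ that it sends to vertices already used, including $\psi(D)$. All edges not inside $D'$ go to new pairs. So the next term contributes a factor of at most $\mu(D)+(2km)^k\max_{D'\supsetneq D}\mu(D')$. By Markov's inequality, $Z$ exceeds twice this quantity with probability at most $2^{-m}$. There are only polynomially many cases.
\end{proof}

The second lemma says that the $j$-sets whose common neighbourhood is biased towards a set $B$ must overlap heavily. It holds for all $B$ and all distributions at once, so both may depend on $\Gamma$.

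\begin{lemma}[Sampling lemma]\label{lem:sample}
Fix $\Delta$ and $0<\alpha<1$, let $\zeta=\alpha^3/256$, and for each $n$ fix $W\subseteq[n]$. A.a.s.\ the following holds. Let $W'=W$, or $W'=N_\Gamma(w;W)$ for some vertex $w$. Let $B\subseteq W'$, and let $j\le\Delta$ satisfy $p^j|W'|\ge\log^3n$. Suppose that $t$ is a random $j$-subset of $[n]$, avoiding $w$ in the second case, all of whose values satisfy
\begin{equation}\label{eq:biased}
|N^*_\Gamma(t;B)|>p^j(|B|+\alpha|W'|).
\end{equation}
Then $\EE\bigl(p^{-|t\cap t'|}-1\bigr)>\zeta$, where $t'$ is an independent copy of $t$.
\end{lemma}

\begin{proof}
Fix $j$, and in the second case fix $w$ and expose its edges. With probability $1-n^{-\omega(1)}$, every relevant $j$-set has at most $(1+\alpha/4)p^j|W'|$ common neighbours in $W'$.

Let $m=\lceil p^{-j}/\zeta\rceil$, so that $m\log n=o(|W'|)$. Call a sequence $t_1,\dots,t_m$ of relevant $j$-sets \emph{scattered} if $\sum_{i,i'}(p^{-|t_i\cap t_{i'}|}-1)\le2\zeta m^2$. For such a sequence, the variables $Z_u=|\{i:t_i\subseteq N_\Gamma(u)\}|$ with $u\in W'\setminus\bigcup_it_i$ are independent, with mean $mp^j$ and variance at most $2\zeta(mp^j)^2$. By Chebyshev's inequality, each is below $(1-\alpha/4)mp^j$ with probability at most $\alpha/8$. So with probability $1-e^{-\Omega(|W'|)}$, we have $Z_u\ge(1-\alpha/4)mp^j$ for all but $\alpha|W'|/4$ vertices $u\in W'$. This survives a union bound over the at most $n^{jm}$ sequences and over $j$ and $w$.

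Suppose now that $\EE(p^{-|t\cap t'|}-1)\le\zeta$. For $m$ independent copies of $t$, the sum above has expectation at most $\zeta m^2+mp^{-j}\le2\zeta m^2$. Hence some sequence of values of $t$ is scattered. Summing $Z_u$ over $u\in W'\setminus B$, we find a term $t_i$ with at least $p^j(|W'\setminus B|-\alpha|W'|/2)$ common neighbours in $W'\setminus B$. It has at most $p^j(|B|+3\alpha|W'|/4)$ common neighbours in $B$, contrary to~\eqref{eq:biased}.
\end{proof}

\section{Hypergraph Containers}\label{sec:cont}

A vertex set is \emph{independent} in a hypergraph $\cH$ if it contains no edge. A \emph{cover} of $\cH$ is a family $\cF$ of nonempty sets such that each edge of $\cH$ contains one of them. Its \emph{$q$-weight} is $w_q(\cF)=\sum_{E\in\cF}q^{|E|}$. We need three container theorems. The first tolerates very large edges, the second loses no logarithm when the edges have bounded size, and the third also applies to sets that span few edges.

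\begin{theorem}[{Campos and Cheng~\cite[Theorem 1.1]{CC}}]\label{thm:CC}
Let $\cH$ be a hypergraph on a set $V$, and let $0<q<\delta<1/2$. There is a map $g\colon2^V\to2^V$ such that each independent set $I$ has a subset $S$ with $|S|\le2^8(\log|V|)^2q|V|/\delta$ for which $I\subseteq g(S)$ and $\cH[g(S)]$ has a cover of $q$-weight at most $\delta q|V|$.
\end{theorem}

\begin{theorem}[{Campos and Samotij~\cite[Theorem A]{CS}}]\label{thm:CS}
Let $\cH$ be an $r$-uniform hypergraph on $V$, and let $0<q\le1/(4r^2)$. There is a map $g\colon2^V\to2^V$ such that each independent set $I$ has a subset $S$ with $|S|\le8r^2q|V|$ for which $I\subseteq g(S)$ and $\cH[g(S)]$ has a cover of $q$-weight at most $q|V|$ whose members all have size at least two.
\end{theorem}

\begin{theorem}[{Saxton and Thomason, see~\cite[Corollary 3.6]{ST}}]\label{thm:ST}
For all $r\ge2$ and $\rho>0$ there is $c>0$ with the following property. Let $\cH$ be an $r$-uniform hypergraph on $V$ with average degree $d>0$, and let $0<\tau\le c$. Suppose that for $2\le j\le r$ each $j$-set lies in at most $c\tau^{j-1}d$ edges. Then there is a family of at most $\exp(c^{-1}\tau|V|\log(1/\tau))$ subsets of $V$, each spanning at most $\rho e(\cH)$ edges, such that every set spanning at most $c\tau^re(\cH)$ edges lies in one of them.
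\end{theorem}

For us $V$ is always a set of pairs, so containers are graphs. The next lemma shows that a container of $G\subseteq\Gamma$ inherits the relative degrees of $G$ at most vertices.

\begin{lemma}[Degrees in containers]\label{lem:deg}
For every $\eta>0$ there is $0<\beta<1$ such that the following holds if $pn\to\infty$. Suppose that to each graph $S$ on $[n]$ with at most $\beta pn^2$ edges we assign a family $\mathcal C(S)$ of at most $e^{\beta pn^2}$ graphs on $[n]$. Then with probability at least $1-e^{-\beta pn^2}$, for all such $S\subseteq\Gamma$, all $\hG\in\mathcal C(S)$ and all $W\subseteq[n]$, all but $\eta n$ vertices $v$ satisfy
\[\deg_{\hG\cap\Gamma}(v;W)\le p\deg_{\hG}(v;W)+\eta pn.\]
\end{lemma}

\begin{proof}
Fix $S,\hG,W$ and a set $A$ of at least $\eta n$ vertices. The sum $\sum_{v\in A}\deg_{(\hG\cap\Gamma)\setminus S}(v;W)$ is independent of the event $S\subseteq\Gamma$. It is a sum of independent variables with values in $[0,2]$, and its mean is at most $pn^2$. If all $v\in A$ violate the inequality, then it exceeds its mean by at least $(\eta^2-2\beta)pn^2$. For $\beta\le\eta^2/4$ this has probability at most $e^{-cpn^2}$, where $c=c(\eta)>0$. As $\sum_Sp^{e(S)}\le(e/\beta)^{\beta pn^2}$, the total failure probability is at most $4^n(e^2/\beta)^{\beta pn^2}e^{-cpn^2}$. This suffices when $\beta\ll\eta$.
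\end{proof}

\section{Proof Sketch and Key Lemmas}\label{sec:sketch}

Suppose that $G\subseteq\Gamma$ has large minimum degree but does not contain $H$. We set aside a small random proportion $G_1$ of the edges of $G$. As in~\cite{CMMR}, we apply Theorem~\ref{thm:CC} to the hypergraph formed by the copies of $H$ in $K_n$ with their $G_1$-edges removed. This gives a dense graph $\hG\supseteq G$ and a light family $\cF$ of graphs such that every copy of $H$ in $\hG$ contains a member of $\cF$ outside $G_1$. We reach a contradiction by constructing a copy that does not.

A small set $X$ of vertices have low degree in $\hG$ or carry too much of the weight of $\cF$, and a small set $Y$ of pairs carry too much weight. We first cover $X$ by bounded pieces of $H$ embedded in $G_1$, keeping the boundaries of the pieces away from $X$ and $Y$. In~\cite{CMMR} the analogous step takes place in a random graph and uses Janson's inequality, and the rest of $H$ goes into the complete graph by the local lemma. In our setting both host graphs depend on the adversary, and both steps need different arguments.

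We begin with the lemma that embeds the rest of $H$.

\begin{lemma}[Dense embedding lemma]\label{lem:dense}
For all $\Delta\ge1$ and $\gamma>0$ there are $\eta,M>0$ such that the following holds for all $b\in\mathbb N$, $c>0$ and large $n$. Let $G$ and $H$ be $n$-vertex graphs with $\delta(G)\ge(\frac\Delta{\Delta+1}+\gamma)n$ and $\Delta(H)\le\Delta$. Let $P\subseteq P^+\subseteq V(H)$ with $|P^+|\le\eta n$, and let $\phi_0$ embed $H[P]$ into $G$. Put $\Pi=(V(H)\setminus P)\times(V(G)\setminus\phi_0(P))$. Call the sets
\[\Pi\cap\bigl(\{y\}\times V(G)\bigr)\quad\text{and}\quad\Pi\cap\bigl((V(H)\setminus P^+)\times\{v\}\bigr)\]
the \emph{lines} of $y\in V(H)$ and of $v\in V(G)$. Let $\Sigma$ be a family of nonempty subsets of $\Pi$, each of size at most $b$, such that
\[\sum_{\sigma\in\Sigma\colon\sigma\cap\Lambda\ne\emptyset}n^{-|\sigma|}\le n^{-c}\qquad\text{for every line }\Lambda.\]
Then there is a random embedding $\phi\supseteq\phi_0$ of $H$ into $G$ that never contains a member of $\Sigma$ and satisfies $\PP(\sigma\subseteq\phi)\le(M/n)^{|\sigma|}$ for all $\sigma\subseteq\Pi$.
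\end{lemma}

Taking $\Sigma=\emptyset$ and $P^+=P$ gives $\exth\le\Delta/(\Delta+1)$. The unbalanced complete $(\Delta+1)$-partite graph gives the reverse inequality, so Theorem~\ref{thm:ext} follows.

The two lemmas that cover $X$ share the following assumptions.

\begin{setting}\label{set}
Let $\Delta\ge3$ and $0<\eps\le(\Delta+3)^{-2}$, and suppose that $n^{-1/\lambda+\eps}\le p\le n^{-\eps}$. Put $k=2\Delta^4$ and $\alpha=1/(20(\Delta+1)^2)$. Before $\Gamma$ is drawn, fix disjoint sets $W_0,W_1,W_2\subseteq[n]$ with $|W_0|=\lfloor pn/10\rfloor$ and $|W_1|=|W_2|=\lfloor n/3\rfloor$. A tuple $(G,J,X,Y)$ is \emph{admissible} if
\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} $G\subseteq\Gamma$ and $\deg_G(v;W_i)\ge\frac\Delta{\Delta+1}p|W_i|$ for all $v\in[n]$ and $i\in\{0,1,2\}$,
\item $J$ is a graph with $|J|\le k$ and $\Delta(J)\le\Delta$, and
\item $X$ is a set of at most $\alpha n/8$ vertices, and $Y$ is a set of at most $pn^{2-\eps}$ pairs of vertices.
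\end{enumerate}
A vertex set \emph{avoids} $(X,Y)$ if it contains no vertex of $X$ and no pair of $Y$.
\end{setting}

By~\eqref{eq:ell}, we have $\ell(n,p)\le n^{1-\eps}$ in this setting. The first lemma lets us cover all but $O(\ell(n,p))$ vertices of $X$ with arbitrary pieces of $H$.

\begin{lemma}[Covering one of many vertices]\label{lem:many}
There is $C_0=C_0(\Delta)$ such that in Setting~\ref{set} the following holds a.a.s. Let $(G,J,X,Y)$ be admissible, $x\in V(J)$, and $U\subseteq[n]$ with $|U|\ge C_0\ell(n,p)$. Then some embedding of $J$ into $G$ sends $x$ into $U$ and sends $V(J)\setminus\{x\}$ to a subset of $W_2$ that avoids $(X,Y)$.
\end{lemma}

As in~\cite{ABET,ABKN}, each remaining vertex $v$ will host a vertex $x$ that lies in no triangle. The neighbours of $x$ are then confined to a set of size $O(pn)$, and a vertex adjacent to many of them cannot be embedded after them, because the common neighbourhood is usually empty. We therefore embed all such vertices together with $N(x)$, into sets of size $\Theta(pn)$.

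\begin{definition}[Core]
The \emph{core} of a vertex $x$ in a graph of maximum degree at most $\Delta$ is obtained from $N[x]$ by repeatedly adding a vertex with more than $\lambda$ neighbours in the current set, for as long as there is one.
\end{definition}

The order of the additions does not affect the result. The next lemma shows that the core is sparse enough to be embedded at the smaller scale, with room to spare.

\begin{lemma}[Core lemma]\label{lem:core}
Let $\Delta\ge4$ and $\Delta(J)\le\Delta$. Let $x$ lie in no triangle of $J$, and let $K$ be its core. Then $|K|\le\Delta^2$, and every $D\subseteq V(J)\setminus\{x\}$ with $|D|\ge3$ satisfies
\[(\Delta+1)|D|-2e(D)\ge2\Delta+5-2\max\{|D\setminus K|,2\}.\]
\end{lemma}

\begin{lemma}[Covering a prescribed vertex]\label{lem:one}
In Setting~\ref{set}, suppose that $\Delta\ge4$ and $p=\Omega(n^{-2/(\Delta+3)})$. Then a.a.s.\ the following holds. Let $(G,J,X,Y)$ be admissible, let $x$ lie in no triangle of $J$, and let $K$ be its core. Let $S\subseteq X$ with $|S|\le p^{-2}\log n$, and let $v\notin S$. Then there is an embedding $\phi$ of $J$ into $G$ such that $\phi(x)=v$, all other vertices are sent into $(W_0\cup W_1)\setminus S$, and $\phi(V(J)\setminus K)$ avoids $(X,Y)$.
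\end{lemma}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:almost}}\label{sec:proof}

\begin{proof}
We treat both theorems together. For Theorem~\ref{thm:main}, call a vertex of $H$ \emph{spare} if it lies in no triangle. For Theorem~\ref{thm:almost}, pad $H$ to $n$ vertices with isolated vertices, and call these spare. In the first case $\ell(n,p)=O(p^{-2})$ by~\eqref{eq:ell}. So in both cases it suffices to embed all $n$-vertex graphs $H$ with $\Delta(H)\le\Delta$ and at least $C\ell(n,p)$ spare vertices, for some large $C$.

Choose $0<\eps\le(\Delta+3)^{-2}$ so small that $p\ge n^{2\eps}q_0$, where $q_0=n^{-1/\lambda}$. When $p>n^{-\eps}$, the result follows from Theorems~\ref{thm:old} and~\ref{thm:ext}. We therefore assume $p\le n^{-\eps}$.

Let $k$ and $\alpha$ be as in Setting~\ref{set}, and put $k_0=\lceil3/\eps\rceil$ and $L=2\Delta k+k_0+1$. Let $\eta_1$ and $M\ge1$ be given by Lemma~\ref{lem:dense} for $\Delta$ and $\gamma/2$. Choose $\eta\ll\eta_1,\gamma,\alpha,1/L$, take $\beta$ from Lemma~\ref{lem:deg} with input $\eta/2$, and put $p_1=\beta p$. Finally, let $C$ be large in terms of these constants and of $C_0$ from Lemma~\ref{lem:many}.

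\subsubsection*{The Reserved Graph and the Container}

Form $\Gamma_1$ by keeping each edge of $\Gamma$ independently with probability $\beta$. Independently, choose $W_0,W_1,W_2$ uniformly at random, with the sizes that Setting~\ref{set} prescribes for $p_1$. Then $\Gamma_1\sim G(n,p_1)$. So with probability $1-o(1)$ it has at most $\beta pn^2$ edges and satisfies the conclusion of Lemma~\ref{lem:many} and, for Theorem~\ref{thm:main}, that of Lemma~\ref{lem:one}. By Markov's inequality, a.a.s.\ $\Gamma$ is such that this has conditional probability at least $1/2$.

For a graph $G_1$ on $[n]$ and an $n$-vertex graph $H$ with $\Delta(H)\le\Delta$, define a hypergraph on $E(K_n)$ by
\[\cH(H,G_1)=\{E(H')\setminus E(G_1):H'\text{ is a copy of $H$ in }K_n\}.\]
Apply Theorem~\ref{thm:CC} to it with $q=n^\eps q_0$ and $\delta=n^{-\eps/2}$. Let $\mathcal C(G_1)$ consist of the containers $g(S)$, over all $H$ and all $S$ of the permitted size. There are at most $n^{\Delta n}$ graphs $H$, and $|S|=O(pn^{2-\eps/2}\log^2n)$, so $|\mathcal C(G_1)|=e^{o(pn^2)}$. Hence a.a.s.\ the conclusion of Lemma~\ref{lem:deg} holds for the assignment $G_1\mapsto\mathcal C(G_1)$.

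Fix $\Gamma$ with both properties, and suppose that $G$ and $H$ satisfy the hypotheses but $H\not\subseteq G$. By Chernoff's bounds, with probability $1-o(1)$ over $\Gamma_1$ and the sets $W_i$, the graph $G_1=G\cap\Gamma_1$ satisfies~\ref{A1} for $p_1$. So we can fix an outcome in which this holds, $e(G_1)\le\beta pn^2$, and the covering lemmas apply to $G_1$.

As $G$ is independent in $\cH=\cH(H,G_1)$, it lies in some $\hG\in\mathcal C(G_1)$ such that $\cH[\hG]$ has a cover $\cF$ with $w_q(\cF)\le\delta qn^2$. The members of $\cF$ are nonempty, so also $w_{q_0}(\cF)\le\delta q_0n^2$. We regard them as graphs without isolated vertices, and call those with at most $k_0$ edges \emph{small}. For a vertex set $A$, let $w(A)$ be the sum of $q_0^{e(F)}$ over the small $F\in\cF$ with $A\subseteq V(F)$. Put
\begin{align*}
X&=\bigl\{v:\ \deg_{\hG}(v)<\bigl(\tfrac\Delta{\Delta+1}+\tfrac\gamma2\bigr)n\ \text{ or }\ w(\{v\})>\sqrt\delta\,q_0n\bigr\},\\
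Y&=\bigl\{uv:\ w(\{u,v\})>\sqrt\delta\bigr\}.
\end{align*}
Since $G\subseteq\hG\cap\Gamma$, Lemma~\ref{lem:deg} and double counting give $|X|\le\eta n/2+2k_0\sqrt\delta\,n\le\eta n$. Likewise $|Y|\le2k_0^2\sqrt\delta\,q_0n^2\le p_1n^{2-\eps}$.

\subsubsection*{The Pre-embedding}

Call $T\subseteq V(H)$ \emph{closed} if $e(D)+e(D,T)\le\lambda|D|$ for every $D\subseteq V(H)\setminus T$. Similar closures are used in~\cite{AB,CMMR}. The \emph{boundary} of $T$ consists of its vertices with a neighbour outside $T$.

\begin{claim}\label{clm:pre}
There are a closed set $P$ with $|P|\le k\eta n$ and an embedding $\phi_0$ of $H[P]$ into $G_1$ such that
\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} $X\subseteq\phi_0(P)$, and no boundary vertex of $P$ is sent into $X$;
\item\label{P2} no two boundary vertices of $P$ at distance at most $k_0$ in $H$ are sent to a pair of $Y$.
\end{enumerate}
\end{claim}

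\begin{claimproof}
Every connected set $T_0$ lies in a connected closed set of size at most $(1+\Delta/2)|T_0|$. To see this, repeatedly add a minimal violating set $D$ to the current set $T$. Such a $D$ is connected, and it has a neighbour in $T$ because $e(D)\le\Delta|D|/2$. Adding it lowers the nonnegative quantity $\Delta|T|-2e(T)$ by more than $2|D|$, which gives the size bound.

Greedily select $\lceil C_0\ell(n,p_1)\rceil$ spare vertices, and then $|X|$ further \emph{ordinary} vertices, all at mutual distance at least $L+2k$. This is possible by the choice of $C$ and $\eta$. For each selected $x$ we define a set $K_x$. If $x$ was selected as spare it is the core of $x$, and if $x$ is ordinary it is $\{x\}$. By Lemma~\ref{lem:core} (or trivially, if $x$ is isolated), $|K_x|\le\Delta^2$. So $N_H[K_x]$ lies in a connected closed set $T_x$ of size at most $k$, the \emph{piece} with \emph{root} $x$. The boundary of $T_x$ is disjoint from $K_x$, and a spare root has the same core in $H[T_x]$ as in $H$. The piece of an isolated vertex is that vertex alone. Distinct pieces are at distance at least $L$.

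We cover $X$ in two rounds. In the first, while the set $U$ of uncovered vertices of $X$ has size at least $C_0\ell(n,p_1)$, we embed a new ordinary piece by Lemma~\ref{lem:many}, adding the vertices used so far to the set to be avoided. Its root goes into $U$ and its other vertices into $W_2\setminus X$.

In the second round, while some $v\in X$ is uncovered, we embed a new spare piece with its root on $v$. For Theorem~\ref{thm:almost} this is trivial. For Theorem~\ref{thm:main} we use Lemma~\ref{lem:one}, where $S$ is the set of the $O(p_1^{-2})$ vertices used so far in this round, and $X\cup S$ is the set to be avoided. A piece from the second round can overlap one from the first only in the root of the latter. When this happens we discard the piece from the first round, which leaves $X$ covered.

Let $P$ be the union of the embedded pieces that remain. Their roots lie on distinct vertices of $X$, so $|P|\le k\eta n$. Properties~\ref{P1} and~\ref{P2} hold by construction, as $L>k_0$.

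It is enough to check that $P$ is closed against connected sets $D$. If $D$ has neighbours in at most one piece, the inequality holds because pieces are closed and $e(D)\le\Delta|D|/2$. Suppose $D$ has neighbours in $t\ge2$ pieces. Then it has a vertex at each of the distances $1,\dots,\Delta k$ from each of these pieces, and these vertices are distinct. So $|D|\ge t\Delta k\ge e(D,P)$, and $e(D)+e(D,P)\le(\Delta|D|+e(D,P))/2\le\lambda|D|$.
\end{claimproof}

\subsubsection*{Translating the Cover}

Call the vertices of $\phi_0(P)$ \emph{taken}. A \emph{position} of a graph $F\subseteq K_n$ is an embedding $\iota$ of $F$ into $H$ that agrees with $\phi_0^{-1}$ on taken vertices, sends all other vertices outside $P$, and sends no edge into $H[P]$. Put
\[\sigma(F,\iota)=\{(\iota(u),u):u\in V(F)\text{ is not taken}\}.\]
Suppose a bijection $\phi\supseteq\phi_0$ satisfies $E(F)\subseteq E(\phi(H))\setminus E(G_1)$. As $\phi_0(H[P])\subseteq G_1$, the restriction $\iota$ of $\phi^{-1}$ to $V(F)$ is then a position, and $\sigma(F,\iota)\subseteq\phi$.

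Let $F\in\cF$ have a position, and consider a component with $f$ edges and $a$ vertices that are not taken.
\begin{enumerate}[label=(\roman*)]
\item\label{c0} If it has no taken vertex, then $n^{-a}\le q_0^{f-1}n^{-2}$ by~\eqref{eq:m2}. It has at most $n\Delta^a$ positions, and at most $\Delta^a$ once the image of one vertex is given.
\item\label{c1} If it has one taken vertex, then $n^{-a}\le q_0^{f-1}n^{-1}$ by~\eqref{eq:m2}. It has at most $\Delta^a$ positions.
\item\label{c2} If it has several taken vertices, then $n^{-a}\le q_0^f$ since $P$ is closed. It has at most $\Delta^a$ positions.
\end{enumerate}
As $q_0n\ge1$, in each case the sum of $n^{-a}$ over the positions of the component is at most $\Delta^aq_0^f$. Multiplying over components and using $|F|\le2e(F)$, we get
\begin{equation}\label{eq:large}
\sum_{F\text{ not small}}\ \sum_\iota\Bigl(\frac Mn\Bigr)^{|\sigma(F,\iota)|}\le\sum_{F\text{ not small}}(M^2\Delta^2q_0)^{e(F)}\le(M^2\Delta^2n^{-\eps})^{k_0}w_q(\cF)=o(1).
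\end{equation}

Let $\Sigma$ consist of the sets $\sigma(F,\iota)$ with $F\in\cF$ small. These are nonempty and have size at most $2k_0$. Let $P^+$ be the set of vertices within distance $k_0$ of $P$, so $|P^+|\le\eta_1n$.

\begin{claim}\label{clm:load}
For every line $\Lambda$, the sum of $n^{-|\sigma|}$ over the $\sigma\in\Sigma$ that meet $\Lambda$ is $O(\sqrt\delta)$.
\end{claim}

\begin{claimproof}
Consider the line of $y\in V(H)\setminus P$. For each small $F$, choose in $O(1)$ ways the vertex sent to $y$, and distinguish the type of its component. Each other component, with $f$ edges say, contributes a factor $O(q_0^f)$.

In case~\ref{c0} the total is $O(w_{q_0}(\cF)/(q_0n^2))=O(\delta)$. In the other cases, the taken vertices of the component are images of boundary vertices of $P$ within distance $k_0$ of $y$, so there are $O(1)$ possibilities for them. In case~\ref{c1} the taken vertex $u$ is outside $X$ by~\ref{P1}, and contributes $O(w(\{u\})/(q_0n))=O(\sqrt\delta)$. In case~\ref{c2}, two taken vertices $u,u'$ form a pair outside $Y$ by~\ref{P2}, and contribute $O(w(\{u,u'\}))=O(\sqrt\delta)$.

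Now consider the line of a vertex $v\in[n]$ that is not taken, so that $v\notin X$. If $\iota(v)\notin P^+$, then the component of $v$ is of type~\ref{c0}. The total is therefore $O(w(\{v\})/(q_0n))=O(\sqrt\delta)$.
\end{claimproof}

\subsubsection*{Applying the Dense Embedding Lemma}

Add to $\hG$ all pairs that meet $X$. The resulting graph has minimum degree at least $(\frac\Delta{\Delta+1}+\frac\gamma2)n$. By Claim~\ref{clm:load}, Lemma~\ref{lem:dense} applies to it with $b=2k_0$ and $c=\eps/5$. By~\eqref{eq:large}, some outcome $\phi$ contains no set $\sigma(F,\iota)$ with $F\in\cF$, whether $F$ is small or not.

By~\ref{P1}, all edges of $\phi(H)$ that meet $X$ lie in $\phi_0(H[P])\subseteq G_1\subseteq\hG$. Thus $\phi(H)\subseteq\hG$, and $E(\phi(H))\setminus E(G_1)$ is an edge of $\cH[\hG]$ that contains no member of $\cF$. This is impossible, since $\cF$ is a cover.
\end{proof}

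\section{Proofs of the Covering Lemmas}\label{sec:cover}

We work in Setting~\ref{set}. By Chernoff's bound we may assume that $\Delta(\Gamma)\le2pn$ and that
\begin{equation}\label{eq:common}
|N^*_\Gamma(t;W)|=(1+o(1))p^{|t|}|W|\ge n^\eps\qquad\text{whenever }|t|\le\lambda\text{ and }W\in\{W_1,W_2\}.
\end{equation}

\subsection{Completing a Partial Embedding}

Both covering lemmas are instances of the following statement: from a well-spread family of embeddings of a part of $J$, one member can be completed.

\begin{lemma}[Completion lemma]\label{lem:complete}
There is $\theta=\theta(\Delta)>0$ such that a.a.s.\ the following holds for $W\in\{W_1,W_2\}$ and every admissible $(G,J,X,Y)$. Let $V(J)=K\sqcup Z$, where $S_z=N_J(z)\cap K$ has size at most $\lambda$ for each $z\in Z$. For $a\in K$ let $R_a$ be a set of at most $n^{1-\eps/2}$ vertices. Suppose that the set $\Omega$ of embeddings of $J[K]$ into $G$ that send each $a$ into $R_a$ is nonempty.

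Define a random injection $\phi$ on $V(J)$ as follows. Choose $\phi|_K$ uniformly from $\Omega$. Then, for each $z\in Z$ in a fixed order, choose $\phi(z)$ uniformly among the unused vertices of $N^*_\Gamma(\phi(S_z);W)$. Assume that
\begin{enumerate}[label=(C\arabic*)]
\item\label{C1} for $B\subseteq Z$, the sum $\sum_\psi\PP(\phi|_B=\psi)^2$ is at most $\theta p^{e(B)-1}n^{-2}$ if $e(B)\ge2$, and at most $p^{-1}n^{-2}$ if $|B|=2$;
\item\label{C2} $\PP(\tau\subseteq\phi(S_z))\le\theta p^{|\tau|}$ for all $z\in Z$ and all nonempty $\tau\subseteq[n]$;
\item\label{C3} $\sum_{w\in[n]}\max_{|\tau|=i}\PP\bigl(\phi(a)=w,\ \tau\subseteq\phi(S_z\setminus\{a\})\bigr)\le\theta p^i$ for all $z\in Z$, $a\in N_J(z)$ and $i\ge1$.
\end{enumerate}
Then some member of $\Omega$ extends to an embedding of $J$ into $G$ that sends $Z$ to a subset of $W$ avoiding $(X,Y)$.
\end{lemma}

\begin{proof}
Take $\beta$ from Lemma~\ref{lem:deg} with input $\alpha/8$, and $\zeta$ from Lemma~\ref{lem:sample}. Put $\beta'=\beta/(8k^4)$ and $q=\beta'p$, and let $\theta\ll\beta',\zeta,1/k$.

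Call an injection on $V(J)$ a \emph{candidate} if it has all the properties required in the conclusion, except that the edges of $J[Z]$ need not go to edges of $G$. Let $\cH$ be the hypergraph on $E(K_n)$ whose edges are the images of $E(J[Z])$ under candidates. It is determined by $J,K,W,X,Y$, the sets $R_a$, and the at most $2kpn^{2-\eps/2}$ edges of $G$ that meet these sets. So it belongs to a family of $e^{o(pn^2)}$ hypergraphs that can be listed before $\Gamma$ is drawn. Apply Theorem~\ref{thm:CS} to each of these, and let $\mathcal C(S)$ collect all the resulting containers $g(S)$. We assume that $\Gamma$ satisfies Lemma~\ref{lem:deg} for this assignment, and Lemma~\ref{lem:sample}.

Suppose that the conclusion fails. Then $G$ is independent in $\cH$, so $G\subseteq\hG$ for some $\hG\in\mathcal C(S)$ with $S\subseteq G$ and $e(S)\le\beta pn^2$. Moreover, $\cH[\hG]$ has a cover $\cF$ with no singletons and at most $n^2q^{1-j}$ members of each size $j$. (If $e(Z)\le1$, simply let $\hG$ consist of the pairs that do not form an edge of $\cH$, with $S=\cF=\emptyset$.) Let $X'$ be the union of $X$ and the set of vertices with more than $(\frac1{\Delta+1}+\alpha)|W|$ non-neighbours in $W$ in the graph $\hG$. By~\ref{A1} and Lemma~\ref{lem:deg}, we have $|X'|\le\alpha n/4\le\alpha|W|$.

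Say that $z\in Z$ \emph{succeeds} if $\phi(z)$ lies outside $X'$, is adjacent in $G$ to all of $\phi(S_z)$, and is adjacent in $\hG$ to the images of the earlier neighbours of $z$ in $Z$.

\begin{claim}\label{clm:succeed}
With probability at least $\frac12(2\Delta+2)^{-k}$, all vertices of $Z$ succeed.
\end{claim}

\begin{claimproof}
Fix $z$. We consider at most $\Delta+1$ \emph{tests} $(W',B,t)$, all determined before $\phi(z)$ is chosen:
\begin{itemize}
\item for $a\in S_z$, with $w=\phi(a)$, take $W'=N_\Gamma(w;W)$, $B=W'\setminus N_G(w)$ and $t=\phi(S_z\setminus\{a\})$;
\item for an earlier neighbour $a\in Z$, with $w=\phi(a)$, take $W'=W$, $B=W\setminus N_{\hG}(w)$ and $t=\phi(S_z)$;
\item finally, take $W'=W$, $B=X'\cap W$ and $t=\phi(S_z)$, and let $w$ be a constant.
\end{itemize}
A test \emph{fails} if~\eqref{eq:biased} holds. In each test, $W'$ and $B$ depend only on $w$. Let $\pi(w)$ be the probability of failure given $w$. Let $D(w)=\EE(p^{-|t\cap t'|}-1)$, where $t,t'$ are independent and have the conditional law of $t$ given $w$. If $\pi(w)>0$, then conditioning both on failure multiplies this expectation by at most $\pi(w)^{-2}$. So Lemma~\ref{lem:sample} gives $\pi(w)^2\le D(w)/\zeta$. On the other hand,
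\[D(w)\le\sum_{i\ge1}\binom\Delta ip^{-i}\max_{|\tau|=i}\PP(\tau\subseteq t\mid w).\]
Hence $\EE D(w)\le2^\Delta\theta$, by~\ref{C2} or~\ref{C3}. By Jensen's inequality, the probability that some test for $z$ fails is at most $\theta'=(\Delta+1)(2^\Delta\theta/\zeta)^{1/2}$.

Suppose that all earlier vertices succeed and no test for $z$ fails. By~\ref{A1} and~\eqref{eq:common}, each test of the first two kinds rules out a proportion of at most $\frac1{\Delta+1}+2\alpha+o(1)$ of the choices for $\phi(z)$. The last test rules out at most $2\alpha+o(1)$. So $z$ succeeds with conditional probability at least $1/(2\Delta+2)$. By induction, all vertices succeed with probability at least $(2\Delta+2)^{-k}-\theta'$.
\end{claimproof}

Let $F$ be a set of $j\ge2$ edges of $J[Z]$, with vertex set $B$. At most $k!\,n^2q^{1-j}$ injections on $B$ send $F$ to a member of $\cF$. By~\ref{C1} and the Cauchy--Schwarz inequality, $\phi|_B$ is one of them with probability at most
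\[\bigl(k!\,n^2q^{1-j}\cdot\theta p^{j-1}n^{-2}\bigr)^{1/2}\le\bigl(k!\,\theta(\beta')^{-k^2}\bigr)^{1/2}.\]
In the same way, two given vertices of $Z$ go to a pair of $Y$ with probability at most $(2|Y|/(pn^2))^{1/2}=o(1)$. As $\theta$ is small, all these events together are less likely than the event in Claim~\ref{clm:succeed}. So some outcome $\phi$ is a candidate that sends $E(J[Z])$ to a subset of $\hG$ containing no member of $\cF$. This contradicts the fact that $\cF$ covers $\cH[\hG]$.
\end{proof}

In both applications we use that, by~\eqref{eq:common}, any given value of $\phi(z)$ has conditional probability at most $2/(p^{|S_z|}|W|)$.

\begin{proof}[Proof of Lemma~\ref{lem:many}]
Shrink $U$ to size $u=\lceil C_0\ell(n,p)\rceil$. We check the hypotheses of Lemma~\ref{lem:complete} with $K=\{x\}$, $R_x=U$ and $W=W_2$. Implicit constants below do not depend on $C_0$.

In~\ref{C2} and~\ref{C3} only singletons $\tau$ matter, and in~\ref{C3} only $a\in Z$. The left-hand sides are at most $1/u$ and $2/(up)$, respectively. Both are at most $\theta p$ if $C_0\ge2/\theta$.

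For~\ref{C1}, let $j=|B\cap N_J(x)|$. The sum in question is the probability that two independent copies of $\phi$ agree on $B$. Distinguishing whether they agree on $x$, and using~\eqref{eq:common} for sets of size at most two, we see that it is
\[O\bigl(n^{-|B|}+u^{-1}n^{-|B|}p^{-j}\bigr).\]
For $|B|=2$ this is $O(n^{-2})$, which suffices as $p=o(1)$. If $e(B)\ge2$, then the first term is $o(p^{e(B)-1}n^{-2})$ by~\eqref{eq:m2}. The second is at most $C_0^{-1}p^{e(B)-1}n^{-2}$, by~\eqref{eq:three} for $J[B\cup\{x\}]$. So~\ref{C1} holds for large $C_0$.
\end{proof}

\subsection{Cores}

\begin{proof}[Proof of Lemma~\ref{lem:core}]
Each vertex added to the core has at least $s=\lceil(\Delta+3)/2\rceil$ neighbours in the current set $T$. It therefore lowers $\Delta|T|-2e(T)$ by at least $3$. This quantity starts at no more than $\Delta^2$ and is never negative, so $|K|\le\Delta+1+\Delta^2/3\le\Delta^2$.

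Write $d=|D|$, $b=|D\setminus K|$ and
\[h=(\Delta+1)d-2e(D)=d+\sum_{a\in D}\bigl(\Delta-\deg_J(a;D)\bigr).\]
We are done whenever $h\ge2\Delta+1$.

First let $d\le\Delta$. Then $h\ge d(\Delta+2-d)\ge2\Delta$, and $h=2\Delta$ only if $D$ is a clique of order $\Delta$. Such a clique contains at most one neighbour of $x$, and each of its vertices has at most one neighbour outside it. The first of its vertices to be added to the core would thus have at most two neighbours in the current set, so none is added. Hence $b\ge\Delta-1\ge3$, and the inequality holds.

Now let $d\ge\Delta+1$. List $D\cap K$ as $a_1,\dots,a_{d-b}$ in order of entry into the core, where $a_1,\dots,a_j$ are the neighbours of $x$. These $j$ vertices are independent and adjacent to $x\notin D$, so each has at most $\min\{d-j,\Delta-1\}$ neighbours in $D$. Using the first bound for $a_1$ and the second for the others gives
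\[d+\sum_{i\le j}\bigl(\Delta-\deg_J(a_i;D)\bigr)\ge\Delta-1+2j,\]
which is also true for $j=0$. For $i>j$, the vertex $a_i$ has at least $s-i+1$ neighbours outside $D$. It contributes at least $2$ to $h$ if $i<s$, and at least $1$ if $i=s$. Therefore
\[h\ge\Delta-1+\min\{2s-1,\ 2(d-b)\}\ge\min\{2\Delta+1,\ 3\Delta+1-2b\}.\]
As $3\Delta+1\ge2\Delta+5$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:one}]
Let $n_0=|W_0|$, $K'=K\setminus\{x\}$ and $Z=V(J)\setminus K$. Since $p=\Omega(n^{-2/7})$, we have $|S|=o(n_0)$ and $pn_0=\Omega(n^{3/7})$. By~\ref{A1} we can choose an $n_0$-set $A\subseteq N_G(v;W_1)\setminus S$. We apply Lemma~\ref{lem:complete} with $W=W_1$ and
\[R_x=\{v\},\qquad R_a=A\ \text{ for }a\in N_J(x),\qquad R_a=W_0\setminus(S\cup\{v\})\ \text{ for }a\in K\setminus N_J[x].\]
Its conclusion is what we need, and $|S_z|\le\lambda$ by the definition of the core. It remains to show that $\Omega\neq\emptyset$ and to verify~\ref{C1}--\ref{C3}.

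For $D\subseteq V(J)\setminus\{x\}$ put
\[f(D)=n_0^{|D\cap K|}\,n^{|D\cap Z|}\,p^{e(D)-e(D\cap Z)}.\]
We have $n_0=\Theta(pn)=\Omega(p^{-(\Delta+1)/2})$. So if $|D|\ge3$ and $b=|D\cap Z|$, Lemma~\ref{lem:core} gives
\begin{equation}\label{eq:f}
f(D)\,p^{e(D\cap Z)}=\Omega\bigl(n_0^2\,p^{e(D)-b-(\Delta+1)(|D|-2)/2}\bigr)=\Omega\bigl(n_0^2\,p^{1/2-\min\{b,2\}}\bigr).
\end{equation}
The last expression has order $n_0^2p^{1/2}$, $n_0np^{1/2}$ or $n^2p^{1/2}$ according as $b=0$, $b=1$ or $b\ge2$.

\begin{claim}\label{clm:count}
A.a.s., for all choices of $G,J,x,v,S$ and $A$, we have $|\Omega|\ge n^{-o(1)}f(K')$.
\end{claim}

\begin{claimproof}
Let $r=e(K')$. The case $r=0$ is clear. Otherwise some vertex was added to the core, so $r\ge2$. Let $\cH$ be the $r$-uniform hypergraph on the pairs of $A\cup W_0$ whose edges are the images of $E(J[K'])$ under the injections that send each $a\in K'$ into $R_a$. By symmetry, all edges arise from equally many injections.

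Put $\tau=p/\log^2n$. Consider a set of $j\ge2$ pairs that lies in an edge of $\cH$, and so is the image of $j$ edges spanning some $D\subseteq K'$ with $|D|\ge3$. Its degree divided by the average degree is $O(n_0^{2-|D|})$. By~\eqref{eq:f}, this is $O(p^{j-1/2})=o(\tau^{j-1})$. So Theorem~\ref{thm:ST} applies with $\rho=(2\Delta+3)^{-k}$, and yields $e^{o(pn_0^2)}$ containers. Apply Lemma~\ref{lem:deg} with $\eta=\alpha/8$ to $\Gamma[A\cup W_0]$, assigning these containers to the empty graph. The failure probability $e^{-\Omega(pn_0^2)}$ allows a union bound over all $e^{O(n_0\log n)}$ possibilities for $J$, $x$, $A$ and the sets $R_a$.

Suppose that $G[A\cup W_0]$ lies in a container $\hG$. By~\ref{A1}, all but $\alpha n_0$ vertices of $\hG$ have at most $(\frac1{\Delta+1}+\alpha)n_0$ non-neighbours in $W_0$. Using only such vertices, embed the independent set $N_J(x)$ into $A$, and then embed the rest of $K'$ greedily. Each vertex has at least $n_0/(2\Delta+2)$ choices. So $\hG$ spans more than $\rho e(\cH)$ edges of $\cH$, a contradiction. Hence $G$ spans $\Omega(\tau^re(\cH))$ edges of $\cH$, which proves the claim.
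\end{claimproof}

Let $D\subseteq V(J)\setminus\{x\}$, and let $\psi$ be an injection from $D$ to $[n]\setminus\{v\}$. Consider the graph on $K\cup D$ formed by the edges of $J$ that meet $K$. Apply Lemma~\ref{lem:extcount} to it, prescribing $\psi$ and $x\mapsto v$. Let the remaining neighbours of $x$ range over $[n]$, and the other remaining vertices over $W_0$. Together with its edge to $x$, a neighbour of $x$ contributes a factor $pn=\Theta(n_0)$. So at most $n^{o(1)}\max_{D'}f(D\cup K')/f(D')$ members of $\Omega$ can lead to $\phi|_D=\psi$, where $D\subseteq D'\subseteq D\cup K'$. Each does so with conditional probability $O(f(K')/f(D\cup K'))$. With Claim~\ref{clm:count}, we obtain
\begin{equation}\label{eq:marg}
\PP(\phi|_D=\psi)\le n^{o(1)}\max_{D\subseteq D'\subseteq D\cup K'}\frac1{f(D')}.
\end{equation}
For all other maps $\psi$ the probability is zero. In what follows, recall that $p^{1/2}\le n^{-\eps/2}$, which absorbs the factor $n^{o(1)}$.

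For~\ref{C1}, take $D=B$ and bound the sum of squares by the largest probability. If $e(B)\ge2$, then $1/f(D')=O(p^{e(B)-1/2}n^{-2})$ by~\eqref{eq:f}. If $|B|=2$, then $1/f(D')=O(p^{-1/2}n^{-2})$, directly when $D'=B$ and by~\eqref{eq:f} otherwise. This gives~\ref{C1}.

The event in~\ref{C3} is a union of $O(1)$ events $\phi|_D=\psi$, where $D$ consists of $a$ and $i$ vertices of $S_z\setminus\{a\}$. Apply~\eqref{eq:f} to $D'\cup\{z\}$. This set has at least three vertices, and $z$ has at least $i+1$ neighbours in it. Hence $f(D')np^{i+1}$ is $\Omega(n^2p^{1/2})$ if $a\in Z$, and $\Omega(n_0np^{1/2})$ if $a\in K$. So the event has probability at most
\begin{equation}\label{eq:C3}
n^{o(1)}p^{i+1/2}/n\quad\text{if }a\in Z,\qquad\qquad n^{o(1)}p^{i+1/2}/n_0\quad\text{if }a\in K.
\end{equation}
There are at most $n$ possible values of $\phi(a)$ in the first case and at most $n_0$ in the second. This gives~\ref{C3}.

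Finally, the probability in~\ref{C2} is at most $n^{o(1)}p^{|\tau|-1}/n_0$. For $|\tau|\ge2$ this follows from the second bound in~\eqref{eq:C3}. For $|\tau|=1$ it follows from~\eqref{eq:marg}, as every nonempty $D'\subseteq K'$ has $f(D')=\Omega(\min\{n_0,n_0^2p\})=\Omega(n_0)$. Since $pn_0=\Omega(n^{3/7})$, we get~\ref{C2}.
\end{proof}

\section{Proof of the Dense Embedding Lemma}\label{sec:dense}

We first show how to distribute a bounded degree graph evenly over a reduced graph. The lemma is a variant of~\cite[Lemma 3.1]{LY}. The idea of its proof, a weighted greedy assignment in random order tuned by Brouwer's theorem, is due to Lin and Yang. In this section each vertex counts as a non-neighbour of itself.

\begin{lemma}[Balanced homomorphisms]\label{lem:hom}
Let $0<\gamma<1/(\Delta+1)$, $s=1/(\Delta+1)-\gamma$ and $\kappa=\gamma/(4\Delta+4)$. Fix a graph $R$ on $[r]$ in which each vertex has at most $sr$ non-neighbours. Let $H$ be an $n$-vertex graph with $\Delta(H)\le\Delta$, and let $Q\subseteq V(H)$. Then every homomorphism $H[Q]\to R$ with fibres of size at most $\kappa n/r$ extends to a homomorphism $H\to R$ with fibres of size $(1+o(1))n/r$.
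\end{lemma}

\begin{proof}
Let $T=\lceil4\Delta^2/\gamma\rceil$, and choose $L$ with $re^{-L/r}<\min\{\gamma/4,1/(2r)\}$. Give the vertices of $H$ independent uniform times in $[T]$. Order them by time, breaking ties between neighbours by a fixed proper $(\Delta+1)$-colouring. Given $w\in[0,L]^r$, label the vertices outside $Q$ in this order. A label is \emph{available} for $x$ if it is adjacent in $R$ to the labels of all labelled neighbours of $x$. As $\Delta s<1$, some label is available. Choose an available label $i$ with probability proportional to $e^{w_i}$.

Let $\Phi_i(w)$ be the expected proportion of vertices of $H$ with label $i$. This is continuous in $w$. By Brouwer's theorem, the map that replaces each $w_i$ by the point of $[0,L]$ nearest to $w_i+1/r-\Phi_i(w)$ has a fixed point $w$. There, $\Phi_i>1/r$ implies $w_i=0$, and $\Phi_i<1/r$ implies $w_i=L$.

Suppose that the $\Phi_i$ are not all equal to $1/r$. Then both $0$ and $L$ occur as weights. So there is a nonempty proper set $I\subseteq[r]$ whose weights exceed all other weights by at least $L/r$. Put $\vartheta=|I|/r$ and $\Phi_I=\sum_{i\in I}\Phi_i$. The weights in $I$ are positive, so $\Phi_I\le\vartheta$. Any vertex with an available label in $I$ takes a label in $I$ with probability at least $1-re^{-L/r}$.

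If $\vartheta>\Delta s$, then this applies to every vertex outside $Q$. So $1-\Phi_I\le\kappa(1-\vartheta)+re^{-L/r}<1-\vartheta$, a contradiction. Otherwise $js<\vartheta\le(j+1)s$ for some $0\le j<\Delta$. Then it applies to every $x\notin N_H[Q]$ with at most $j$ earlier neighbours. We have $|N_H[Q]|\le\gamma n/4$. With probability at least $1-\gamma/4$ the times in $N_H[x]$ are distinct, and given this, the number of earlier neighbours is uniform on $\{0,\dots,\deg x\}$. Thus
\[\Phi_I\ge\frac{j+1}{\Delta+1}-\frac{3\gamma}4>(j+1)s\ge\vartheta,\]
again a contradiction.

So each fibre has expected size $n/r$. Generate the labels from independent random variables attached to the vertices. Each of these influences labels only within distance $T(\Delta+1)+1$, so the bounded differences inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:dense}]
We may assume $\gamma<1/(\Delta+1)$. Choose $\eta\ll\gamma,1/\Delta$, and put
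\[d=\gamma/10,\qquad\beta=\eta\gamma^{\Delta+1}/8,\qquad\mu=\beta(d/2)^\Delta/4.\]
Let $\eps\ll\mu$, take $r_1$ from Lemma~\ref{lem:reg}, and put $\xi=\mu/(2r_1)$ and $M=10/\xi$.

We first replace $\Sigma$ by a family with small codegrees. Let $\theta=n^{-c/b}$. Call a nonempty set $\tau\subseteq\Pi$ with $|\tau|\le b$ \emph{heavy} if
\[w(\tau):=\sum_{\sigma\in\Sigma\colon\sigma\supseteq\tau}n^{|\tau|-|\sigma|}\ge\theta^{b-|\tau|}.\]
Let $\Sigma^*$ consist of the minimal heavy sets. Members of $\Sigma$ are heavy, so it suffices to avoid $\Sigma^*$. For every line $\Lambda$ and every nonempty $\tau'\subseteq\Pi$,
\begin{equation}\label{eq:codeg}
\sum_{\tau\in\Sigma^*\colon\tau\cap\Lambda\ne\emptyset}n^{-|\tau|}\le2^b\theta\qquad\text{and}\qquad\sum_{\tau\in\Sigma^*\colon\tau\supsetneq\tau'}n^{|\tau'|-|\tau|}\le2^b\theta.
\end{equation}
Indeed, multiply each term by $w(\tau)\theta^{|\tau|-b}\ge1$ and exchange the order of summation. The first sum is then at most $2^b\theta^{1-b}n^{-c}$, and the second is at most $2^b\theta^{|\tau'|+1-b}w(\tau')$. Unless the second sum is empty, $\tau'$ is not heavy.

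We build the embedding by a random process in three stages. Each \emph{step} offers at least $2\xi n$ options for changing the current partial embedding $\phi$. An option is \emph{blocked} if the resulting map would contain a member of $\Sigma^*$. If more than $\xi n$ options are blocked, the process \emph{jams} and stops. Otherwise it takes a uniformly random unblocked option. We also stop if the goal of Stage~1 or Stage~2 is not met. We show that each of these two events has probability $o(1)$, and we treat jams at the end.

\subsubsection*{Stage 1: Absorbers}

We combine the absorbing method~\cite{RRS} with a switch in the spirit of~\cite{SS}. Choose a set $A$ of $\lceil\eta n\rceil$ vertices of $H$ at distance at least three from each other and from $P^+$. For each $x\in A$ in turn, embed $x$ and then its neighbours, one per step. The options for a vertex are the unused vertices adjacent to the images of all its embedded neighbours.

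For $v\in V(G)$ and a set $T$ of at most $\Delta$ vertices of $G$, call $x\in A$ a \emph{$(T,v)$-absorber} if $\phi(x)$ is adjacent to all of $T$ and $v$ is adjacent to all of $\phi(N_H(x))$. Any $\Delta+1$ vertices of $G$ have at least $2\gamma n$ common neighbours, of which at least $\gamma n$ are neither used nor blocked. So, whatever happened before, $x$ becomes a $(T,v)$-absorber, or the process jams, with probability at least $\gamma^{\Delta+1}$. The goal of this stage is that every pair $(T,v)$ has at least $4\beta n$ absorbers. By Chernoff's bound and a union bound, the stage is completed without meeting it with probability $o(1)$.

\subsubsection*{Stage 2: Embedding Almost Everything}

Here we run a simple version of the random greedy algorithm of~\cite{KSS}. Let $P_1$ be the set embedded so far, so $|P_1|\le(\Delta+3)\eta n$. Apply Lemma~\ref{lem:reg} to $G-\phi(P_1)$, obtaining clusters $V_1,\dots,V_r$ of size $m$ and a graph $R$. Each vertex of $R$ has at most $sr$ non-neighbours, where $s=1/(\Delta+1)-\gamma/2$. Note that $\mu m\ge\xi n$.

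Let $Q=N_H[P_1]\setminus P_1$. For $x\notin P_1$, let $I_x$ be the common neighbourhood of $\phi(N_H(x)\cap P_1)$. If $x$ has $j$ neighbours in $P_1$, then $|I_x\cap V_i|<dm$ for at most $jsr$ labels $i$. We can therefore define a homomorphism $\psi\colon H[Q]\to R$ greedily, with $|I_x\cap V_{\psi(x)}|\ge dm$, having at least $r/(\Delta+1)$ choices for each vertex. Always taking a least used label keeps the fibres of size at most $(\Delta+1)|Q|/r+1\le dm/2$. As $\eta$ is small, Lemma~\ref{lem:hom} with $\gamma/2$ extends $\psi$ to $H-P_1$, with fibres of size at most $(1+2\eps)m$.

Go through the vertices of $H-P_1$, starting with those of $Q$. The options for $x$ are the unused vertices of $V_{\psi(x)}$ adjacent to the images of all its embedded neighbours. If there are fewer than $2\mu m$, we \emph{skip} $x$. The goal is to skip at most $2\beta n$ vertices.

Fix $i$ and $U\subseteq V_i$. For $x\in\psi^{-1}(i)$, let $U_x$ be the set of vertices of $U$ adjacent to the images of all currently embedded neighbours of $x$. Call a step \emph{unlucky for $U$} if it shrinks some $U_x$ with $|U_x|\ge\eps m$ to less than $d/2$ times its size. At most $2\Delta m$ steps embed a neighbour of $\psi^{-1}(i)$. By regularity, each is unlucky with conditional probability at most $\Delta\eps/\mu$. So the probability that some $i$ and $U$ have at least $\beta m/\Delta$ unlucky steps is at most
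\[r\,2^m\,2^{2\Delta m}(\Delta\eps/\mu)^{\beta m/\Delta}=o(1).\]

Suppose the goal is missed. Then for some $i$ we skip at least $\beta m$ vertices of $\psi^{-1}(i)\cap Q$, or at least $\beta m$ vertices of $\psi^{-1}(i)\setminus Q$. Let $U$ be the unused part of $V_i$, taken after $Q$ has been processed in the first case, and at the end of the stage in the second. For each of these skipped vertices $x$, the set $U_x$ starts with at least $\beta m/2$ elements. When $x$ is skipped it has fewer than $2\mu m=(d/2)^\Delta\beta m/2$. So the step of some neighbour of $x$ was unlucky for $U$, and there are at least $\beta m/\Delta$ such steps. As we saw, this has probability $o(1)$.

\subsubsection*{Stage 3: Switching}

Choose a uniformly random bijection $\pi$ from the skipped vertices to the unused vertices of $G$. For each skipped $y$ in turn, let $T$ be the set of images of its embedded neighbours and let $v=\pi(y)$. The options are the $(T,v)$-absorbers that have not been moved yet, and there are at least $2\beta n$ of them. Taking the option $x$ means \emph{inserting} $y$ at $\phi(x)$ and \emph{moving} $x$ to $v$. The neighbours of $x$ were embedded in Stage~1 and never move, so this \emph{switch} gives a partial embedding again. If the process never stops early, it is \emph{complete} and produces an embedding of $H$ that contains no member of $\Sigma^*$.

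\subsubsection*{Spreadness and Jams}

If the process is complete, let $\Phi$ be the final map. If it jams, let $h=\lceil3b/c\rceil$ and draw $h$ distinct blocked options of that step uniformly at random. Form $\Phi$ from the current map by adding all the new pairs of these options and deleting the old pairs of the absorbers they move.

\begin{claim}\label{clm:spread}
For all $\sigma\subseteq\Pi$ we have $\PP(\text{complete and }\sigma\subseteq\Phi)\le(5/(\xi n))^{|\sigma|}$. If $|\sigma|\le bh$, then $\PP(\text{jam and }\sigma\subseteq\Phi)=O(n^{-|\sigma|})$.
\end{claim}

\begin{claimproof}
Each pair of $\sigma$ arises from a placement in Stage~1 or~2, from an insertion, or from a move. Call an inserted pair $(y,u)$ and a moved pair $(x,v)$ of $\sigma$ \emph{twins} if they arise from the same switch. In that case $x$ was placed on $u$ in Stage~1, the pair $(x,u)$ is not in $\Phi$, and $\pi(y)=v$. Specify for each pair how it arises and whether it has a twin, in at most $5^{|\sigma|}$ ways. If there are $t$ couples of twins, match them up in one of $t!$ ways.

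These data prescribe the outcome of one step of the first two stages for each placed pair and for each couple of twins, and these steps are distinct. In a complete run they also prescribe $t$ values of $\pi$, which has conditional probability at most $1/t!$. Given $\pi$, they prescribe the outcome of one switch for each couple of twins and for each other inserted or moved pair, and these switches are distinct. In total $|\sigma|$ outcomes are prescribed, each with conditional probability at most $1/(\xi n)$. This gives the first bound.

For the second, treat the $h$ final draws as steps, and ignore the condition on $\pi$. Specifying which pairs arise from which draw costs a constant factor, and so does $t!$.
\end{claimproof}

Suppose the process jams while embedding or inserting $y$, and in the latter case let $v=\pi(y)$. For each blocked option fix a member of $\Sigma^*$ that it would create. This member contains a new pair of that option, so it meets the line of $y$ or, as $A\cap P^+=\emptyset$, the line of $v$. Let $\tau_1,\dots,\tau_h$ be the members belonging to the drawn options. With conditional probability $1-O(1/n)$, no absorber moved by one drawn option occurs in the member belonging to another. Then all the $\tau_i$ lie in $\Phi$, and each contains a pair that lies in none of the others.

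Fix $y$ and $v$. Given $\tau_1,\dots,\tau_{i-1}$ with union $\upsilon$, the sum of $n^{-|\tau_i\setminus\upsilon|}$ over the possible $\tau_i$ is $O(\theta)$. This follows from~\eqref{eq:codeg} on distinguishing the $O(1)$ possibilities for $\tau_i\cap\upsilon$. By Claim~\ref{clm:spread}, the probability of a jam is thus $O(n^2\theta^h)=o(1)$.

So the process is complete with probability at least $1/2$. Conditioning on this and using Claim~\ref{clm:spread} once more gives the required random embedding.
\end{proof}

\section{Proof of Proposition~\ref{prop:lower}}\label{sec:lower}

\begin{proof}
Let $c=\min\{\gamma,1\}/(8\Delta)$ and $\ell=\ell(n,p)$. By~\eqref{eq:ell}, $\ell=n^{2-\Delta}p^{1-\binom{\Delta+1}2}\ge p^{-2}$. Fix a set $U$ of $\lfloor c\min\{n,\ell\}\rfloor$ vertices. Delete from $\Gamma$ all edges inside $U$, and all edges disjoint from $U$ that lie in a copy of $K_{\Delta+1}$ meeting $U$. Afterwards no such copy meets $U$.

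A.a.s.\ all degrees of $\Gamma$ are $(1+o(1))pn$, and each vertex of $U$ loses at most $2cpn$ edges. For $w\notin U$, apply Lemma~\ref{lem:extcount} to $K_{\Delta+1}$, with one vertex sent to $w$, a second ranging over $U$, and the others over $[n]$. Then $\mu(D)\le c\ell n^{\Delta-1}p^{\binom{\Delta+1}2}=cpn$. For $|D'|=j\ge2$ we have
\[\mu(D')\le n^{\Delta+1-j}p^{\binom{\Delta+1}2-\binom j2}\le\max\{n/\ell,1\}\le np^2,\]
because the middle expression is log-convex in $j$ and equals $n/\ell$ and $1$ at $j=2$ and $j=\Delta+1$. So a.a.s.\ each $w\notin U$ lies in at most $3cpn$ cliques meeting $U$, and loses at most $3\Delta cpn$ edges.
\end{proof}

\section{Concluding Remarks}

For $\Delta\ge4$, Theorem~\ref{thm:main} and Proposition~\ref{prop:lower} identify the order of magnitude of $p$ from which $Cp^{-2}$ vertices outside triangles suffice. For $\Delta=3$, Theorems~\ref{thm:old} and~\ref{thm:ext} together with Proposition~\ref{prop:lower} leave a gap of $(\log n)^{1/3}$. Our argument does not close it, since Lemma~\ref{lem:core} needs $\Delta\ge4$.

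For $p=o(n^{-2/(\Delta+3)})$, one may ask when the $C\ell(n,p)$ unused vertices in Theorem~\ref{thm:almost} can be replaced by as many vertices outside triangles. We do not expect this to be possible throughout the range of that theorem, for the following heuristic reason. Let $F$ be $K_{\Delta+1}$ with one edge subdivided. If $p=o(n^{-2(\Delta-1)/(\Delta(\Delta+1))})$, then the expected number of copies of $F$ through a given vertex is $o(pn^2)$, so the adversary should be able to destroy them all. This would exclude an $F$-factor, although such a factor has linearly many vertices outside triangles.

Finally, the factor $n^\eps$ in Theorem~\ref{thm:almost} pays for the logarithms in Theorem~\ref{thm:CC} and lets us dispose of the large members of the cover by a union bound. We do not know whether it can be replaced by a constant.

\begin{thebibliography}{99}\small
\bibitem{AB} P. Allen and J. B\"ottcher, \emph{Partition universality for graphs of bounded degeneracy and degree}, arXiv:2211.15819.
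\bibitem{ABET} P. Allen, J. B\"ottcher, J. Ehrenm\"uller and A. Taraz, \emph{The bandwidth theorem in sparse graphs}, Adv. Comb. (2020), Paper 6.
\bibitem{ABHKP} P. Allen, J. B\"ottcher, H. H\`an, Y. Kohayakawa and Y. Person, \emph{Blow-up lemmas for sparse graphs}, arXiv:1612.00622.
\bibitem{ABKNrob} P. Allen, J. B\"ottcher, Y. Kohayakawa and M. Neve, \emph{Robustness of the Sauer--Spencer theorem}, arXiv:2507.03676.
\bibitem{ABKN} P. Allen, J. B\"ottcher, Y. Kohayakawa and M. Neve, \emph{Local resilience for containment of bounded degree spanning subgraphs}, arXiv:2609.14834.
\bibitem{BLS} J. Balogh, C. Lee and W. Samotij, \emph{Corr\'adi and Hajnal's theorem for sparse random graphs}, Combin. Probab. Comput. 21 (2012), 23--55.
\bibitem{BMS} J. Balogh, R. Morris and W. Samotij, \emph{Independent sets in hypergraphs}, J. Amer. Math. Soc. 28 (2015), 669--709.
\bibitem{BE} B. Bollob\'as and S. E. Eldridge, \emph{Packings of graphs and applications to computational complexity}, J. Combin. Theory Ser. B 25 (1978), 105--124.
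\bibitem{CC} M. Campos and X. Cheng, \emph{Containers meets Park--Pham}, arXiv:2612.07914.
\bibitem{CDMM} M. Campos, G. Dahia, J. P. Marciano and G. O. Mota, \emph{Size-Ramsey for bounded-degree graphs via containers}, arXiv:2612.15401.
\bibitem{CMMR} M. Campos, P. Morris, R. Morris and O. Riordan, \emph{Universality in random graphs via containers}, arXiv:2612.11595.
\bibitem{CS} M. Campos and W. Samotij, \emph{Towards an optimal hypergraph container lemma}, arXiv:2408.06617.
\bibitem{Cat} P. A. Catlin, \emph{Embedding subgraphs and coloring graphs under extremal degree conditions}, Ph.D. thesis, Ohio State University, 1976.
\bibitem{CG} D. Conlon and W. T. Gowers, \emph{Combinatorial theorems in sparse random sets}, Ann. of Math. 184 (2016), 367--454.
\bibitem{FN} A. Ferber and R. Nenadov, \emph{Spanning universality in random graphs}, Random Structures Algorithms 53 (2018), 604--637.
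\bibitem{HLS} H. Huang, C. Lee and B. Sudakov, \emph{Bandwidth theorem for random graphs}, J. Combin. Theory Ser. B 102 (2012), 14--37.
\bibitem{JLR} S. Janson, T. \L uczak and A. Ruci\'nski, \emph{Random Graphs}, Wiley, 2000.
\bibitem{KSS} J. Koml\'os, G. N. S\'ark\"ozy and E. Szemer\'edi, \emph{Blow-up lemma}, Combinatorica 17 (1997), 109--123.
\bibitem{KS} J. Koml\'os and M. Simonovits, \emph{Szemer\'edi's regularity lemma and its applications in graph theory}, in: Combinatorics, Paul Erd\H os is Eighty, Vol. 2, 1996, 295--352.
\bibitem{LS} C. Lee and B. Sudakov, \emph{Dirac's theorem for random graphs}, Random Structures Algorithms 41 (2012), 293--305.
\bibitem{LY} J. Lin and H. Yang, \emph{Packing sufficiently large graphs with one bounded maximum degree}, arXiv:2612.05794.
\bibitem{NS} R. Nenadov and N. \v Skori\'c, \emph{On Koml\'os' tiling theorem in random graphs}, arXiv:1611.09466.
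\bibitem{RRS} V. R\"odl, A. Ruci\'nski and E. Szemer\'edi, \emph{A Dirac-type theorem for 3-uniform hypergraphs}, Combin. Probab. Comput. 15 (2006), 229--251.
\bibitem{SS} N. Sauer and J. Spencer, \emph{Edge disjoint placement of graphs}, J. Combin. Theory Ser. B 25 (1978), 295--302.
\bibitem{ST} D. Saxton and A. Thomason, \emph{Hypergraph containers}, Invent. Math. 201 (2015), 925--992.
\bibitem{Sch} M. Schacht, \emph{Extremal results for random discrete structures}, Ann. of Math. 184 (2016), 333--365.
\bibitem{SV} B. Sudakov and V. H. Vu, \emph{Local resilience of graphs}, Random Structures Algorithms 33 (2008), 409--433.
\end{thebibliography}

\end{document}
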